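\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Ev}{\mathcal E}
\newcommand{\pf}[1]{\medskip\noindent\emph{Proof of #1: }}
\newcommand{\epf}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}
\title{A universal genealogy for populations in a spatial continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study neutral populations of finite, fluctuating density in two dimensions. We assume that the population depends only weakly on distant randomness, and that its present configuration never rules out a common ancestor for two given individuals. We prove that the whole genealogy of a sample is then governed by two numbers, a dispersal rate $\sigma^2$ and a radius $\kappa$. If the sampled individuals are at distance at least $r$ from each other, their genealogy agrees, up to an error that is polynomially small in $r$, with that of Brownian motions which merge on coming within distance $\kappa$. This holds in the plane and on tori of any size, uniformly in time. We also obtain the Wright--Mal\'ecot formula with a polynomial error, uniformly in the sampling distance, and Kingman's coalescent on large tori. The assumptions are verified for the individual based model behind the spatial $\Lambda$-Fleming-Viot process at every sufficiently large finite intensity, for its Gaussian version at every intensity, and for every supercritical contact process on $\Z^2$.
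\end{abstract}

\section{Introduction}

In the 1940s, Wright (1943) and Mal\'ecot (1948) calculated the probability that two genes, sampled at a given distance from a population spread over the plane, are identical by descent. Their formula still underlies the study of isolation by distance. Its derivation requires both independent reproduction and a uniform density, and Felsenstein (1975) showed that these cannot coexist. The density has to be regulated locally. But then an ancestral lineage moves through a random environment, about which its own history carries information, and the lineages of a sample no longer form a Markov process.

Barton, Depaulis \& Etheridge (2002) argued that this should hardly matter. Distant lineages should behave like independent Brownian motions, and everything that happens at short range should be absorbed into a few effective parameters. Barton, Etheridge \& V\'eber (2010) identified two gaps in this picture: there were no explicit models for which it could be justified, and it did not cover samples of more than two genes without further hypotheses. They described a population of discrete individuals in $\R^2$, driven by local extinction and recolonisation. Its genealogy being intractable, they let the density tend to infinity. For the limit, the spatial $\Lambda$-Fleming-Viot process, they showed that events of bounded size lead to Kingman's coalescent on a torus of side $L$, on the timescale $L^2\log L$. Our aim is to close both gaps at finite density, for a general class of populations.

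When the local density is fixed or tends to infinity, much is known. We mention Sawyer (1977) and Forien (2022) for the Wright--Mal\'ecot formula, Cox (1989) and Cox \& Durrett (2002) for Kingman's coalescent on the torus, and Etheridge et al.\ (2024) for the motion of one lineage. Koepernik (2024) describes spatial genealogies when only the total population size is regulated. The closest work to ours concerns lattice models with fluctuating density. Birkner, \v Cern\'y, Depperschmidt \& Gantert (2013) and Birkner, \v Cern\'y \& Depperschmidt (2016) proved central limit theorems for a lineage in the discrete time contact process and in logistic branching random walks of high density. For the latter model, Birkner, Depperschmidt \& Schl\"uter (2024) showed that two lineages at distance $r$ remain distinct at time $r^{2\beta}$, $\beta\geq1$, with probability tending to $1/\beta$. These proofs use regeneration times built for the model at hand.

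That last result, like convergence to Kingman's coalescent, gives the first term of an expansion in the inverse of a logarithm. Neighbourhood size is invisible at this order. We shall identify the genealogy of any finite sample up to an error which is a negative \emph{power} of the sampling distance, and so to all orders in that expansion. The answer is the same for every population in our class: lineages are Brownian motions that merge at an effective distance $\kappa$. For two lineages, this is the picture proposed by Barton, Depaulis \& Etheridge (2002). The idea of replacing a short range interaction by a hard disc is also familiar in physics, where $\kappa$ is called a scattering length (see Lieb \& Yngvason 2001).

The main obstacle is the memory of a single lineage. Multiscale methods are well established for random walks in dynamic environments that do not mix uniformly; see Allasia et al.\ (2024), who treat uniformly elliptic walks under a random Markov property. A lineage has no ellipticity, since it can only visit living individuals. We use instead the fact that the population at a given time is independent of the randomness which drives it afterwards, and show that this randomness locates the lineage to within a bounded distance.

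The paper is organised as follows. Section \ref{model} gives the assumptions and the examples, and Section \ref{results} the main results. We study one lineage in Section \ref{single} and distant lineages in Section \ref{far}. The radius $\kappa$ is constructed in Section \ref{proof WM}, and the main theorem is proved in Section \ref{proof main}. Appendix \ref{app} checks the assumptions for the examples.

\section{The model}\label{model}

Time is counted backwards, so that $t+1$ is earlier than $t$. We write $\delta(K)$ for any \emph{negligible} function, meaning one that is $O(K^{-k})$ for every $k$. It may change from line to line, as may the positive constants $c$ and $C$.

The population is driven by a \emph{noise} $(\xi_{z,t})_{z\in\Z^2,t\in\Z}$ of i.i.d.\ variables in a standard Borel space. The \emph{layer} $\xi_t=(\xi_{z,t})_z$ governs the passage from time $t+1$ to time $t$. The state $\eta_t$ is a non-empty, locally finite set of individuals in $\R^2$, possibly carrying marks. Each of them has one ancestor in $\eta_{t+1}$, which may be itself.

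We name individuals by \emph{sites} $(z,i)$, with \emph{cell} $z\in\Z^2$ and \emph{label} $i\in\{0,1,2,\dots\}$. The site $(z,i)$ stands for the $i$th individual, in lexicographic order, of $z+[-\frac12,\frac12)^2$. If $i=0$, or there is no such individual, it stands for the individual nearest to $z$. (Ties are broken uniformly at random, using variables that we include in $\eta_t$.) Distances between sites are distances between their cells. We write $p_t(a)$ for the cell and rank at time $t+1$ of the ancestor of the individual $a$ at time $t$. A \emph{lineage} is a sequence of sites with $X_{t+1}=p_t(X_t)$.

\begin{assumption}\label{ass}
\begin{description}
\item[(A1)] The state $\eta_t$ is a function of $(\xi_s)_{s\geq t}$, and $(\eta_t,p_t)$ is a function of $(\eta_{t+1},\xi_t)$. Both functions are measurable and commute with integer translations of space and time. The law of the positions and ancestry of the individuals is invariant under rotation by $\pi/2$.
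\item[(A2)] For each $K\geq1$ there is a map $i\mapsto p^K_0(0,i)$, with values in $\{(y,j):|y|\leq K,\ j\leq K\}$ and determined by $\{\xi_{z,t}:|z|\leq K,\ 0\leq t<K\}$, such that
$$\prob\big[p_0(0,i)\neq p_0^K(0,i)\text{ for some }i\big]\leq\delta(K).$$
\item[(A3)] For any two sites, the conditional probability given $\eta_0$ that their lineages eventually merge is almost surely positive.
\end{description}
\end{assumption}

Thus (A1) describes a homogeneous Markov population at equilibrium, and (A2) says that distant randomness has little effect on one generation. Condition (A3) is purely qualitative. It must hold if any two individuals are to have a common ancestor, and it excludes, for instance, two species living side by side. There is no small parameter, and no monotonicity or duality is assumed.

We define $p^K_t(z,i)$ by translation. Let $\T(L)$ be the torus of integer side $L$. A family of populations on the tori $\T(L)$, driven by noise of the same kind, \emph{follows the same local rule} if, outside an event of probability $\delta(L)$, its ancestor maps equal $p_t^{\lfloor\sqrt L\rfloor}$ for all $0\leq t\leq L^3$. This allows for eventual extinction.

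The voter model obviously satisfies Assumption \ref{ass}. Here are three examples in which the density fluctuates.

\begin{itemize}
\item \textbf{The disc model} (Berestycki, Etheridge \& Hutzenthaler 2009; Barton, Etheridge \& V\'eber 2010, Section 2). Events $(t,x,r,u)$ form a Poisson process of intensity $dt\otimes dx\otimes\zeta(dr,du)$, where $\zeta\neq0$ is finite with compact support in $(0,\infty)\times(0,1)$. An event has no effect if $B(x,r)$ is empty. Otherwise a parent is drawn uniformly from the individuals in the disc, each of them dies independently with probability $u$, and offspring of the parent are placed in the disc as a Poisson process of intensity $um$.
\item \textbf{The Gaussian model} (Barton, Kelleher \& Etheridge 2010). Events $(t,x)$ form a homogeneous Poisson process. Let $u(y)=u_0e^{-|y-x|^2/w_1^2}$, with $0<u_0<1$. A parent is drawn with weights $e^{-|y-x|^2/w_2^2}$, an individual at $y$ dies with probability $u(y)$, and offspring are placed with intensity $m\,u(y)\,dy$.
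\item \textbf{The contact process} on $\Z^2$ in continuous time. Individuals die at rate one, and give birth at a constant rate onto each vacant neighbouring point.
\end{itemize}

\begin{thm}\label{examples}
Assumption \ref{ass} holds for a stationary version of the Gaussian model for every $m>0$, of the disc model for every $m\geq m_0(\zeta)$, and of the contact process for every supercritical birth rate. The versions on $\T(L)$, started at time $2L^3$ from a Poisson configuration of intensity $m$ (from the full lattice, for the contact process), follow the same local rule.
\end{thm}

\section{The genealogy of a well-separated sample}\label{results}

For $\mathbf x=(x_1,\dots,x_n)$ put $d(\mathbf x)=\min_{i\neq j}|x_i-x_j|$, and let $[x]$ be a lattice point nearest to $x$. The \emph{sample at} $\mathbf x$ consists of the sites $([x_i],0)$. Unless we say otherwise it is taken at time $0$. Its genealogy is encoded by the times $\tau_{ij}\geq1$ at which lineages $i$ and $j$ first occupy the same site.

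\begin{defn}
In the \emph{Brownian disc coalescent} with parameters $(\sigma,\kappa)$, lineages follow independent Brownian motions $W^i=x_i+\sigma B^i$. When two lineages come within distance $\kappa$ they merge, and continue along the path of smaller index. We write $\tilde\tau_{ij}$ for the time at which $i$ and $j$ first share a lineage.
\end{defn}

Let us explain why one radius should be enough. Two lineages that come within a large distance $\rho$ will, in a time polynomial in $\rho$, either merge or separate again. We know almost nothing about this encounter. However, as a function of the separation $z$ of the pair, the probability of any event on a much larger scale is close to a radial harmonic function, that is, to an affine function of $\log|z|$. The encounter therefore matters only through its effect on the mean of $\log|z|$. There is exactly one value $\log\kappa$ that can be assigned to a merged pair so as to preserve this mean. We shall show that this value stabilises, at a polynomial rate, as $\rho\to\infty$.

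\begin{thm}\label{main}
Under Assumption \ref{ass} there exist $\sigma,\kappa,b\in(0,\infty)$ with the following property. For each $n\geq2$ there is $C$ such that, whenever $\mathbf x\in(\Z^2)^n$ and $d(\mathbf x)\geq r\geq1$, the genealogy of the sample at $\mathbf x$ can be coupled with the Brownian disc coalescent started from $\mathbf x$ so that
$$\prob\Big[\max_{i<j}|\tau_{ij}-\tilde\tau_{ij}|>r\Big]\leq Cr^{-b}.$$
The same holds for populations on $\T(L)$ which follow the same local rule, with the same $\sigma,\kappa,b$ and with $C$ independent of $L$.
\end{thm}

The coalescence times are at least of order $r^2$, and may be vastly larger, so the discrepancy $r$ is small. For a pair of lineages we can also treat short distances. Let $\tau$ be the coalescence time of the sample at $(0,x)$. The probability of identity under mutation at rate $\mu$ is $F_\mu(x)=\E[e^{-2\mu\tau}]$. We write $K_0$ for the modified Bessel function of the second kind.

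\begin{thm}\label{WM}
Under Assumption \ref{ass}, any two individuals almost surely have a common ancestor. With $\sigma,\kappa,b$ as above and $\theta=\sqrt{2\mu}/\sigma$, there is a function $\varepsilon(x)=O(|x|^{-b})$, not depending on $\mu$, such that as $\mu\to0$
$$\sup_{x\in\Z^2\setminus\{0\}}\bigg|F_\mu(x)-\frac{K_0(\theta|x|)-\varepsilon(x)}{K_0(\theta\kappa)}\bigg|=O(\mu^b).$$
\end{thm}

The denominator is traditionally written $\mathcal N+\log(1/(\theta\kappa_{\rm loc}))$, where $\mathcal N$ is the neighbourhood size and $\kappa_{\rm loc}$ the local scale. Our $\kappa$ is thus an absolute constant times $\kappa_{\rm loc}e^{-\mathcal N}$. Theorem \ref{main} shows that larger well-separated samples bring in no further parameter. Its leading order is the following.

\begin{cor}\label{kingman}
On $\T(L)$, take samples of size $n$ with $d(\mathbf x)\geq L/\log L$, and put $\varpi_L=L^2\log L/(2\pi\sigma^2)$. As $L\to\infty$, the times $(\tau_{ij}/\varpi_L)_{i<j}$ converge jointly in law to those of Kingman's coalescent.
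\end{cor}

\begin{remark}
The constants $\sigma$ and $\kappa$ are not explicit, and our exponent $b$ is very small. We have not verified (A2) for the disc model down to its survival threshold, nor for the Bolker--Pacala model. Events whose size grows with $L$ are outside our framework.
\end{remark}

\section{Some estimates for a single lineage}\label{single}

Let $\F_t=\sigma(\xi_s:s\geq t)$ and $\G_t=\sigma(\xi_s:s<t)$. These are independent, and $\eta_t,p_t,p_{t+1},\dots$ are $\F_t$-measurable. Auxiliary randomness, independent of the noise, may be included in all the $\G_t$.

The \emph{$K$-truncated} lineage uses $p^K$ in place of $p$. Its steps are at most $K$, and its step at time $t$ is determined by layers $t,\dots,t+K-1$. Fix $k$, and start at time $t$ from any random site within $K^k$ of a $\G_t$-measurable point. Summing (A2) over the cells that can be reached gives
\begin{equation}\label{trunc}
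\prob\big[\text{the true and $K$-truncated lineages differ by time }t+K^k\,\big|\,\G_t\big]\leq\delta(K).
\end{equation}

Let $M_s(\eta_0;a,a')$ be the conditional probability given $\eta_0$ that the lineages of $a$ and $a'$ merge within $s$ steps. By (A1), $\mathcal H_t=\G_t\vee\sigma(\eta_t)$ is a filtration. A true lineage started, at or before time $u$, from a $\G_u$-measurable site is adapted to it from time $u$ on. Since $\G_t$ and $\F_t$ are independent, two such lineages satisfy, for $t\geq u$,
\begin{equation}\label{markov}
\prob[X_{t+s}=X'_{t+s}\,|\,\mathcal H_t]=M_s(\eta_t;X_t,X'_t).
\end{equation}
By (A3), for every finite set $S$ of sites there are $s_0$ and $c_0>0$ such that
\begin{equation}\label{merge}
\prob\Big[\min_{a,a'\in S}M_{s_0}(\eta_0;a,a')\geq c_0\Big]\geq0.9.
\end{equation}
We have no control on how $c_0$ depends on $S$. To use (\ref{merge}), we must therefore confine a lineage to a set of \emph{bounded} size without looking at $\F_t$.

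\begin{defn}
A random site $\alpha$ is \emph{$K$-located at time $t$}, with \emph{anchor} $Y\in\Z^2$, if $\alpha$ is $\G_{t+K}$-measurable with label at most $K$, the point $Y$ is $\G_t$-measurable, and $|\alpha-Y|\leq K^2$.
\end{defn}

For example, a $K$-truncated lineage started from a fixed site at time $0$ is $K$-located at each time $t\geq K$. Its anchor is its cell at time $t-K$.

\begin{lemma}\label{zoom}
There is a negligible function $\delta$ with the following property. Let $K\leq\ell$ be powers of two, and let $X$ be the lineage of a site which is $\ell$-located at time $t$. Then there is a site $\alpha_K$, $K$-located at time $t+2\ell$, such that $\prob[X_{t+2\ell}\neq\alpha_K\,|\,\G_t]\leq\delta(K)$.
\end{lemma}

\pf{Lemma \ref{zoom}}
Suppose that a site is $J$-located or $2J$-located at time $u$, and follow its $J$-truncated lineage for $s\in\{2J,4J\}$ steps. The endpoint is $\G_{u+s+J}$-measurable, and the cell reached at time $u+s-J$ is $\G_{u+s}$-measurable. So the endpoint is $J$-located at time $u+s$. By (\ref{trunc}), it lies on the true lineage except with conditional probability $\delta(J)$.

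If $K=\ell$, do this once with $J=\ell$ and $s=2\ell$. Otherwise do it successively for $J=\ell/2,\ell/4,\dots,K$, with $s=2J$ at every stage but the last, where $s=4K$. The durations add up to $2\ell$. The errors add up to at most $\sum_{j\geq0}\delta(2^jK)$, which is negligible.
\epf

Now let $\ell$ be a power of two and let $\hat X$ be an $\ell$-truncated lineage. Write $Z_t$ for its cell. Let $V_t$ consist of its label and of the layers $t,\dots,t+\ell-1$, seen from $Z_t$. Then $(Z_t,V_t)$ is a Markov chain for the filtration $(\G_{t+\ell})$, whose transitions commute with translations of $Z$. We write $\prob_v$ for its law started from $(0,v)$. The \emph{overlap} of two laws is one minus their total variation distance.

\begin{lemma}\label{overlap}
There is $c>0$ such that the following hold for all large $\ell$, all $v,v'$ and each unit vector $\mathbf e\in\Z^2$.

\noindent$(a)$ The laws of $V_{4\ell}$ under $\prob_v$ and $\prob_{v'}$ have overlap at least $c$.

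\noindent$(b)$ Under $\prob_v$, the laws of $(Z_{4\ell},V_{4\ell})$ and $(Z_{4\ell}+\mathbf e,V_{4\ell})$ have overlap at least $c$.
\end{lemma}

\pf{Lemma \ref{overlap}}
Under $\prob_v$ the layers from $\ell$ onwards have their usual law, and $\hat X_\ell$ is $\ell$-located at time $\ell$. Let $X$ be its true lineage. Fix $K$ with $\delta(K)\leq0.1$ in Lemma \ref{zoom}, and let $Y$ be the resulting anchor at time $3\ell$. Take $s_0,c_0$ from (\ref{merge}) for $S=\{(z,i):|z|\leq K^2+1,\ i\leq K\}$. They do not depend on $\ell$ or $v$.

For $(a)$, run two copies with independent layers $\ell,\dots,3\ell-1$, obtaining anchors $Y$ and $Y'$. Take a further independent noise $\xi^*$, and set
$$\xi_{Y+z,t}=\xi'_{Y'+z,t}=\xi^*_{z,t},\qquad t\geq3\ell.$$
Each copy has the correct law. From time $3\ell$ on, $X-Y$ and $X'-Y'$ are lineages of the population $\eta^*$ driven by $\xi^*$. Their sites at time $3\ell$ are functions of $\eta^*_{3\ell}$ and of variables independent of $\xi^*$. Both lie in $S$ with probability at least $0.8$. By (\ref{markov}) and (\ref{merge}), they merge by time $3\ell+s_0\leq4\ell$ with probability at least $0.7c_0$. By (\ref{trunc}), we conclude that $V_{4\ell}=V'_{4\ell}$ and $Z'_{4\ell}-Z_{4\ell}=Y'-Y$ with probability at least $0.7c_0-\delta(\ell)$.

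For $(b)$, use the same initial state and the same layers $\ell,\dots,3\ell-1$ in both copies, and repeat the argument with $Y'=Y+\mathbf e$.
\epf

\begin{propn}\label{one}
There is $\sigma>0$ such that the following hold for each fixed $k$, all large $\ell$ and $1\leq t\leq\ell^k$, uniformly in the initial states.

\noindent$(a)$ For two initial states whose cells are at distance $\Delta$, the laws of $(Z_t,V_t)$ are within $C(\Delta+\ell^3)\sqrt{\ell/t}$ in total variation.

\noindent$(b)$ $\prob_v[\max_{s\leq t}|Z_s|>\ell^3\sqrt t\,]\leq\delta(\ell)$.

\noindent$(c)$ Under $\prob_v$, $Z_t$ can be coupled with $\sigma B_t$ so that $\E|Z_t-\sigma B_t|\leq C\ell^3t^{11/24}$.
\end{propn}

\pf{Proposition \ref{one}}
We cut time into blocks of length $4\ell$. In each block, $Z$ moves by at most $4\ell^2$.

$(a)$ We may assume $t\geq\ell^3$. By Lemma \ref{overlap}$(a)$, the two copies of $V$ can be made equal within $\ell$ blocks, except with probability $(1-c)^\ell$. The cells are then within $\Delta+8\ell^3$. We continue with the coupling of Mineka (1973). Let $\pi$ be the law of the next block increment together with the new value of $V$. By Lemma \ref{overlap}$(b)$, there is a measure $\nu$ of mass $c$ such that both $\nu$ and its translate by $\mathbf e$ are dominated by $\pi$. Give the two copies the outcomes $(y,y+\mathbf e)$ with measure $\nu(dy)/2$, the outcomes $(y+\mathbf e,y)$ with measure $\nu(dy)/2$, and equal outcomes otherwise. The copies of $V$ remain equal, and the difference of the cells performs a lazy simple random walk in direction $\mathbf e$. We bring its two coordinates to zero in turn. This takes more than $N$ blocks with probability at most $C(\Delta+\ell^3)/\sqrt N$.

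$(b)$ By Lemma \ref{overlap}$(a)$, the chain of block increments and values of $V$ forgets its initial state geometrically, at a rate independent of $\ell$. Summing means and covariances over blocks gives a vector $v_\ell$ and a matrix $\Sigma_\ell=O(\ell^3)$ such that, for all $t$ and $v$,
\begin{equation}\label{moments}
\E_vZ_t=tv_\ell+O(\ell^2),\qquad \mathrm{Cov}_v(Z_t)=t\Sigma_\ell+O(\ell^4).
\end{equation}
Start from the site $(0,0)$ in the usual noise, and take $t=\ell^j$ with $j$ arbitrary. By (A1) and (\ref{trunc}), $Z_t$ can be coupled with its rotation by $\pi/2$ so that they are within distance $2$, except with probability $\delta(\ell)$. Likewise the $\ell$-truncated and $2\ell$-truncated lineages agree except with probability $\delta(\ell)$. Comparing first and second moments in (\ref{moments}), we find that $v_\ell$ is negligible, that $\Sigma_\ell$ is negligibly close to a scalar matrix, and that $\Sigma_\ell-\Sigma_{2\ell}$ is negligible. Hence there is $\sigma\geq0$ such that for $t\leq\ell^k$
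\begin{equation}\label{moments2}
\E_vZ_t=O(\ell^2),\qquad\E_v[Z_tZ_t^{\top}]=\sigma^2t\,\mathrm{Id}+O(\ell^4).
\end{equation}
If $\sigma$ were zero, two copies started $\ell^3$ apart would have asymptotically singular laws at time $\ell^8$. This contradicts $(a)$, so $\sigma>0$.

Geometric forgetting also shows that, at the ends of blocks, $Z_t-tv_\ell$ is within $C\ell^2$ of a martingale with increments at most $C\ell^2$: add the conditional expectation of all later centred increments. Azuma's inequality gives $(b)$.

$(c)$ We use Lindeberg's method. Let $f$ be $1$-Lipschitz. Smoothing it at scale $h$ changes it by $O(h)$, and makes its $j$th derivatives $O(h^{1-j})$. Cut $[0,t]$ into $O(t^{1/4})$ intervals of length $O(t^{3/4})$. Replace the increments of $Z$ over these intervals by Gaussian increments, starting from the last. By (\ref{moments2}), $(b)$ and Taylor's formula,
$$|\E_vf(Z_t)-\E f(\sigma B_t)|\leq Ch+Ct^{1/4}\big(\ell^2+\ell^4h^{-1}+\ell^9t^{9/8}h^{-2}\big).$$
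Take $h=\ell^3t^{11/24}$ and apply Kantorovich--Rubinstein duality.
\epf

\section{Lineages that are far apart}\label{far}

This section applies to the plane (where we put $L=\infty$) and to $\T(L)$. On the torus we take $p=p^{\lfloor\sqrt L\rfloor}$ at all times, and return to the actual population at the end of the proof of Theorem \ref{main}. Then (\ref{trunc}) holds on the torus for $K\leq\sqrt L$. Constants may depend on $n$.

Two systems of $n$ lineages, each with its own noise, \emph{agree from time $u$} if they occupy the same sites at time $u$, their layers from $u$ onwards are equal, and neither has had a merger by time $u$. They then have the same genealogy. Let $\ell(d)$ be the largest power of two not exceeding $d^{1/1000}$. The next result is our substitute for the Markov property.

\begin{propn}\label{restart}
Let $d\leq L$ and $\ell=\ell(d)$, and let $t\in[d,d^{1.99}]$ be an integer. Let $\alpha_1,\dots,\alpha_n$ be $\ell$-located at time $s$ with anchors $Y_i$. Let $y_1,\dots,y_n$ be $\G_s$-measurable lattice points, and $\Delta=\max_i|Y_i-y_i|$. Condition on $\G_s$, and suppose that $d(\mathbf y)\geq d/2$. Then the lineages of the $\alpha_i$ can be coupled with those of a sample taken at $\mathbf y$ at time $s$ so that they agree from time $s+t$, except with probability
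$$C(\Delta+\ell^3)\sqrt{\ell/t}.$$
\end{propn}

\pf{Proposition \ref{restart}}
We may assume that $d$ is large and $\Delta\leq d/100$, since otherwise the bound exceeds one for a suitable $C$. Terms $\delta(\ell)$ can be absorbed in the bound. By (\ref{trunc}) we may truncate all lineages at level $\ell$ until time $s+t$. Condition further on $\G_{s+\ell}$. Each lineage is now a copy of the chain $(Z,V)$ from a fixed initial state.

Send the $i$th lineage of either system to a cemetery if it leaves $B(y_i,d/10)$. By Proposition \ref{one}$(b)$ this has probability $\delta(\ell)$. The modified lineages cannot merge. The $i$th uses only the noise in $B(y_i,d/8)$, and these balls are disjoint. On the torus they are isometric to planar balls, so the planar estimates apply.

Given also $\F_{s+t}$, the $n$ endpoints in either system are therefore independent. The total variation distance between two product measures is at most the sum of the distances between their factors. Averaged over $\F_{s+t}$, the $i$th term of this sum is the distance between the two laws of the pair formed by the $i$th endpoint and $(\xi_u)_{u\geq s+t}$. Outside the cemetery, this pair is determined by $(Z_{s+t},V_{s+t})$ and by independent layers. Proposition \ref{one}$(a)$ gives the result.
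\epf

\begin{propn}\label{brownian}
Let $\rho$ be large and $d(\mathbf x)\geq\rho$. Let $\mathbf W=\mathbf x+\sigma\mathbf B$ and $H=\inf\{t:d(\mathbf W_t)=\rho\}$. One can couple the sample at $\mathbf x$ with $\mathbf W$, an integer stopping time $H'\geq H$ of $\mathbf W$, and a noise $\xi'$ independent of $\mathbf W$, so that the following holds with probability at least $1-C\rho^{-0.004}$. We have $H'\leq H+\rho^2$, and the sample at $\mathbf x$ agrees, from a time no later than $H'+\rho^2$, with the sample taken at $\mathbf W_H$ at time $H'$ in the noise $\xi'$.
\end{propn}

\pf{Proposition \ref{brownian}}
\textbf{One step.} Put $d=d(\mathbf x)$, $h=\lfloor d^{1.96}\rfloor$ and $\ell=\ell(d)$. At time $h$ the truncated lineages are $\ell$-located. As in the last proof, their anchors $Y_i$ are independent up to an error $\delta(d)$. By Proposition \ref{one}$(c)$ and auxiliary randomness, we can construct a $\G_h$-measurable path $(\mathbf W_t)_{t\leq h}$ such that, off an event of probability $\delta(d)$, $\max_i|Y_i-[W^i_h]|$ has mean at most $C\ell^3h^{11/24}$.

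Call the step a failure if some $W^i$ moves by more than $d^{0.99}$ during $[0,h]$. Otherwise apply Proposition \ref{restart} with $s=t=h$. Thus the original sample agrees from time $2h$ with a sample taken at $\mathbf W_h$ at time $h$, in a noise independent of $\mathbf W$. The total probability of failure is at most
$$C\ell^{7/2}h^{-1/24}+\delta(d)\leq Chd^{-2-\beta},\qquad\beta=0.03.$$

\textbf{Iteration.} Put $t_0=0$, $d_j=d(\mathbf W_{t_j})$, $h_j=\lfloor d_j^{1.96}\rfloor$ and $t_{j+1}=t_j+h_j$. Let $J$ be the first index with $t_J\geq H$, and let $H'=t_J$. We compose the one-step couplings. Given the path up to $t_j$ and the $j$th noise, we draw the next piece of path and the next noise from their conditional law in that coupling. By induction $\mathbf W$ is a Brownian motion, and the $j$th noise is independent of its path up to $t_j$. We take $\xi'$ to be the $J$th noise, and continue $\mathbf W$ independently.

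To add up the failure probabilities, choose a smooth function $g$ with $0\leq g\leq C\rho^{-\beta}$ and $|\nabla^2g|\leq C$, equal to $|z|^{-\beta}$ for $\rho/2\leq|z|\leq L/4$, and with $|\nabla^2g|\leq CL^{-2-\beta}$ for $|z|\geq L/4$. The Laplacian of $|z|^{-\beta}$ is $\beta^2|z|^{-2-\beta}$. During one step, a separation $z$ changes by less than $|z|/2$ except with probability $\delta(|z|)$. By It\^o's formula, the conditional mean increase of $\sum_{i<k}g(W^i-W^k)$ in step $j<J$ is therefore at least $h_j(cd_j^{-2-\beta}-CL^{-2-\beta})$. Hence
$$\E\sum_{j<J}h_jd_j^{-2-\beta}\leq C\rho^{-\beta}+CL^{-2-\beta}\,\E H'\leq C\rho^{-\beta/2}.$$
The term in $L$ is absent in the plane. On the torus we used the standard bound $\E H\leq CL^2\log L$.

If no step fails, then $h_{j+1}\geq h_j/2$, so the times $t_j+2h_j$ increase. Also $d_{J-1}\leq2\rho$. The first and last systems thus agree from time $H'+h_{J-1}$, where $h_{J-1}\leq\rho^2$, and $|W^i_{H'}-W^i_H|\leq C\rho^{0.99}$. Finally, we move the sampling points from $\mathbf W_{H'}$ to $\mathbf W_H$ by Proposition \ref{restart}, with $d=\rho$ and $t=\lfloor\rho^{1.99}\rfloor$. This costs $C\rho^{-0.0045}$.
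\epf

\section{Proof of Theorem \ref{WM}}\label{proof WM}

In this section we work with two lineages in the plane.

\subsection{Coalescence of nearby lineages}

\begin{lemma}\label{coal}
There are $c>0$ and an integer $A\geq1$ such that the following holds for every large power of two $\ell$. If two sites are $\ell$-located at time $0$, with anchors within $\ell^3$ of each other, then their coalescence time satisfies $\prob[\tau\leq\ell^A\,|\,\G_0]\geq c$.
\end{lemma}

\pf{Lemma \ref{coal}}
The errors in our couplings may exceed the constant in (\ref{merge}). We therefore use them only to transfer a likely event, namely
$$\mathcal M=\big\{M_{s_0}(\eta_t;X_t,X'_t)\geq c_0\text{ for some }t\in[2\ell,\ell^A/2]\big\}.$$
We shall find $s_0,c_0,A$ such that $\prob[\mathcal M\,|\,\G_0]\geq1/2$. Applying (\ref{markov}) at the first such $t$ then proves the lemma with $c=c_0/2$.

By Lemma \ref{zoom} we can fix a power of two $K_*$ such that, with probability at least $0.95$, we have $(X_{2\ell},X'_{2\ell})=(\alpha_K,\alpha'_K)$ for \emph{all} powers of two $K\in[K_*,\ell]$. Let $Y,Y'$ be the anchors at level $K_*$, and $D=|Y-Y'|$. On this event $D\leq2\ell^3$, and the anchors at each level $K$ are within $2K^2$ of $Y,Y'$. These two properties are $\G_{2\ell}$-measurable. We condition on $\G_{2\ell}$ and assume them. Let $\rho$ be a large fixed integer.

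If $D\leq\rho^2$, then $\alpha_{K_*}-Y$ and $\alpha'_{K_*}-Y$ lie in a fixed finite set. As $\eta_{2\ell}$ is independent of $\G_{2\ell}$, (\ref{merge}) gives $M_{s_0}(\eta_{2\ell};\alpha_{K_*},\alpha'_{K_*})\geq c_0$ with probability at least $0.9$.

If $D>\rho^2$, put $K=\ell(D)\in[K_*,\ell]$ and measure time from $2\ell$. By Proposition \ref{restart} with $t=\lceil D\rceil$, we replace $\alpha_K,\alpha'_K$ by the sample at $(Y,Y')$. By Proposition \ref{brownian}, we replace this by a sample taken at time $H'$ at two lattice points at most $\rho+2$ apart. For $\rho$ large, these couplings fail with probability at most $0.05$, and $\prob[H<D]\leq0.05$. The difference of two Brownian motions reaches distance $D^k$ before distance $\rho$ with probability at most $1/k$, and it leaves that annulus in mean time $O(D^{2k})$. Hence $\prob[H>D^{3k}]\leq0.05$ for a fixed $k$.

At time $H'+\rho^2$, the lineages of the last sample lie in a fixed finite set of sites, relative to the first sampling point, with probability at least $0.95$. By (\ref{merge}), they then satisfy $M_{s_0}\geq c_0$ with probability at least $0.85$, for suitable $s_0,c_0$. In either case the exceptional probabilities add up to less than $1/2$, and we may take $A=9k+1$.
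\epf

Apply the lemma at time $\ell$ to the $\ell$-truncated lineages of two fixed sites. With (\ref{trunc}), it shows that $\prob[\tau<\infty\,|\,\G_\ell]\geq c/2$ with probability tending to one. By L\'evy's zero-one law, $\tau<\infty$ almost surely. This is the first assertion of Theorem \ref{WM}.

We now define an \emph{encounter}. Let $\rho$ be large, and let $z\in\Z^2$ with $0<|z|\leq2\rho$. Run the $\ell(\rho)$-truncated lineages of the sample at $(0,z)$ until a time $s\leq2\rho^{A+1}$. They move by less than $\rho^{A+2}/3$. Let $Y,Y'$ be their anchors at time $s$, and put
$$\Ev=\{|Y-Y'|\geq\rho\}.$$

\begin{lemma}\label{encounter}
One can choose $s=s(z,\rho)$ so that $\prob[\Ev^c]\geq c$ and $\prob[\Ev^c,\ \tau>s]\leq C/\rho$.
\end{lemma}

\pf{Lemma \ref{encounter}}
Let $\ell'\in[\rho,2\rho)$ be a power of two. The event that the $\ell'$-truncated lineages are distinct and within $2\rho$ at time $s$ belongs to $\G_{s+\ell'}$. On this event Lemma \ref{coal} applies at time $s+\ell'$. By (\ref{trunc}),
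$$c\,\prob[\tau>s,\ |X_s-X'_s|\leq2\rho]\leq\prob[s<\tau\leq s+2(2\rho)^A]+\delta(\rho).$$
Summed over $s\in[\rho^{A+1},2\rho^{A+1}]$, the right-hand side is $O(\rho^A)$. So it is $O(1/\rho)$ for some $s$ in this range. Outside an event of probability $\delta(\rho)$, the anchors are within $\ell(\rho)^2$ of $X_s,X'_s$. This gives the second bound. It also shows that $\prob[\Ev^c]\geq\prob[\tau\leq s]-\delta(\rho)$, and the first bound follows from Lemma \ref{coal}.
\epf

\subsection{The effective radius}

From now on $s=s(z,\rho)$ and $\gamma=1/2000$. We prove the formula of Theorem \ref{WM} together with the following conservation law.

\begin{propn}\label{radius}
There is $\kappa\in(0,\infty)$ such that, uniformly for $\rho/2\leq|z|\leq2\rho$,
$$\E\Big[\mathbf 1_\Ev\log\frac{|Y-Y'|}\kappa\Big]=\log\frac{|z|}\kappa+O(\rho^{-\gamma}).$$
\end{propn}

\pf{Proposition \ref{radius} and Theorem \ref{WM}}
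Put $A'=2A+8$. Until further notice, $\mu$ lies in the window $I_\rho=[\rho^{-2A'},\rho^{-A'}]$.

\textbf{Large separations.} Let $|y|\geq\rho/2$, and apply Proposition \ref{brownian} with radius $\rho'=\rho^{1/3}$. By Proposition \ref{restart}, moving a separation of size $\rho'$ by $O(1)$ changes $F_\mu$ by $O(\rho'^{-1/3})$. Hence
$$F_\mu(y)=\E\big[e^{-2\mu H}\varphi(W^2_H-W^1_H)\big]+O(\rho^{-0.004/3}),$$
where $\varphi(w)=F_\mu([w])$ on the circle of radius $\rho'$. The difference $W^2-W^1$ has generator $\sigma^2$ times the Laplacian. In terms of the Fourier coefficients of $\varphi$, the expectation equals
$$\sum_{k\in\Z}\hat\varphi_k\,e^{ik\arg y}\,\frac{K_{|k|}(\theta|y|)}{K_{|k|}(\theta\rho')}.$$
Since $w^kK_k(w)$ decreases in $w$, the terms with $k\neq0$ contribute $O(\rho'/|y|)$. So $F_\mu(y)$ is a constant multiple of $K_0(\theta|y|)$, up to $O(\rho^{-0.004/3})$. To identify the constant, let $y_\mu=[(1/\theta,0)]$ and $q_\mu=F_\mu(y_\mu)/K_0(\theta|y_\mu|)$. Note that $q_\mu$ does not depend on $\rho$. As $K_0(\theta|y|)\leq C\log\rho$, we obtain
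\begin{equation}\label{outer}
F_\mu(y)=q_\mu K_0(\theta|y|)+O(\rho^{-2\gamma}),\qquad|y|\geq\rho/2.
\end{equation}
For $|y|\leq2\rho$, Lemma \ref{coal} gives $c\leq F_\mu(y)\leq1$. Therefore $c\leq q_\mu\log\rho\leq C$.

Recall that $K_0(w)=c_*-\log w+O(w)$ as $w\to0$, for an absolute constant $c_*$. Define $\kappa_\mu$ by $1/q_\mu=c_*-\log(\theta\kappa_\mu)$, and put $G_\mu=(1-F_\mu)/q_\mu$. Then (\ref{outer}) becomes
\begin{equation}\label{outer2}
G_\mu(y)=\log(|y|/\kappa_\mu)+O(\rho^{-\gamma}),\qquad\rho/2\leq|y|\leq\rho^{A+2}.
\end{equation}

\textbf{Small separations.} Let $0<|z|\leq2\rho$ and run the encounter. On $\Ev^c$ the lineages have merged by time $s$, up to probability $C/\rho$. On $\Ev$, Proposition \ref{restart} with $d=\rho$ and $t=\lceil\rho\rceil$ replaces them by the sample at $(Y,Y')$, at a cost $O(\rho^{-1/3})$. Since $\mu s\leq1/\rho$,
$$1-F_\mu(z)=\E\big[\mathbf 1_\Ev\big(1-F_\mu(Y'-Y)\big)\big]+O(\rho^{-1/3}).$$
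Dividing by $q_\mu$ and using (\ref{outer2}), we find
\begin{equation}\label{inner}
G_\mu(z)=\E\big[\mathbf 1_\Ev\log(|Y-Y'|/\kappa_\mu)\big]+O(\rho^{-\gamma}),\qquad0<|z|\leq2\rho.
\end{equation}

\textbf{Matching.} At $z=[(\rho,0)]$ both (\ref{outer2}) and (\ref{inner}) apply, and so
$$\prob[\Ev^c]\log\kappa_\mu=\log|z|-\E\big[\mathbf 1_\Ev\log|Y-Y'|\big]+O(\rho^{-\gamma}).$$
The encounter does not depend on $\mu$, and $\prob[\Ev^c]\geq c$. Thus $\log\kappa_\mu$ varies by $O(\rho^{-\gamma})$ over $I_\rho$. Consecutive windows $I_\rho,I_{\rho^2},I_{\rho^4},\dots$ share an endpoint. Hence $\log\kappa_\mu$ has a finite limit $\log\kappa$ as $\mu\to0$, and is within $O(\rho^{-\gamma})$ of it on $I_\rho$. We may therefore replace $\kappa_\mu$ by $\kappa$ in (\ref{outer2}) and (\ref{inner}). Comparing the two proves Proposition \ref{radius}.

The main term in (\ref{inner}) is now free of $\mu$. By the same chaining of windows, $G_\mu(z)$ has a limit $G(z)$, and $G_\mu(z)=G(z)+O(\rho^{-\gamma})$ for $|z|\leq2\rho$ and $\mu\in I_\rho$. Put $\varepsilon(z)=G(z)-\log(|z|/\kappa)$. Taking $\rho=|z|$ in (\ref{outer2}) shows that $\varepsilon(z)=O(|z|^{-\gamma})$.

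Finally, given a small $\mu$, choose $\rho=\mu^{-1/A'}$. We have $1/q_\mu=K_0(\theta\kappa)+O(\rho^{-\gamma})$. For $|x|\geq\rho$, the formula of Theorem \ref{WM} follows from (\ref{outer}). For $|x|\leq\rho$, it follows from $F_\mu=1-q_\mu G_\mu$ and
$$K_0(\theta\kappa)-G(x)=K_0(\theta|x|)-\varepsilon(x)+O(\theta\rho).$$
In both cases the error is $O(\mu^{\gamma/A'})$.
\epf

\section{Proof of Theorem \ref{main}}\label{proof main}

\subsection{Comparison with Brownian discs}

We may assume that $r$ is large. Define $R$ and $\rho$ by $R^{10}=r$ and $\rho^{A+4}=R$. Let $\Phi$ be a function of the coalescence times, with values in $[0,1]$, which is $(1/r)$-Lipschitz for the supremum norm. We shall show that, uniformly in $\Phi$,
\begin{equation}\label{goal}
|\E\Phi(\tau)-\E\Phi(\tilde\tau)|\leq C\rho^{-\gamma}.
\end{equation}

A \emph{state} $S$ consists of a current time $s$, the positions $\mathbf x$ of the surviving lineages, and a record of the past mergers and their times. Let $U(S)$ be the mean of $\Phi$ when the record is completed by the genealogy of a sample at $\mathbf x$, with its times shifted by $s$. Let $\tilde U(S)$ be the mean when it is completed by the disc coalescent. The two are equal when one lineage remains. Shifting the times in $S$ by at most $u$ changes either by at most $u/r$.

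Call $S$ \emph{simple} if one pair $i<j$ is at distance $\rho$ and all other pairs are at distance at least $R^5$. With this pair fixed, we write $S^\circ$ for the state obtained by merging $j$ into $i$ at the current time.

\begin{lemma}\label{expansion}
Let $S$ be simple. There is $\beta_S\in[-1,1]$ such that the following holds for every state $S'$ with the same record, whose time and positions are within $\rho^{A+2}$ of those of $S$. We have $\tilde U(S'^\circ)=\tilde U(S^\circ)+O(1/\rho)$ and, if $|x'_i-x'_j|\geq\rho$,
$$\tilde U(S')=\tilde U(S^\circ)+\beta_S\log\frac{|x'_i-x'_j|}\kappa+O(1/\rho).$$
\end{lemma}

\pf{Lemma \ref{expansion}}
Say that a state with the same record is \emph{near} $S$ if its positions are within $2R^2$, and its time within $2R^3$, of those of $S$. Take two states near $S$ with the same value of $x_i-x_j$. Use the same path $W^i-W^j$ for both. The remaining coordinates, $W^i+W^j$ and $W^k$ for $k\neq i,j$, are independent of that path. By reflection they can be coupled within time $R^6$, except with probability $O(1/R)$. No other pair meets in that time, except with negligible probability. So the two values of $\tilde U$ differ by $O(1/R)$. In the same way, $\tilde U(S'^\circ)=\tilde U(S^\circ)+O(1/R)$ for every $S'$ near $S$.

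Now start from $S'$, put $z'=x'_i-x'_j$, and stop when $|W^i-W^j|$ reaches $\kappa$ or $R$. The state is then near $S$, except with negligible probability. Radius $R$ is reached first with probability $\log(|z'|/\kappa)/\log(R/\kappa)$. The exit distribution on this event is within $O(|z'|/R)=O(\rho^{-2})$ of a multiple of the uniform law, in total variation. Indeed, by the Poisson kernel this is true without the inner circle, and it is true of the paths that first hit the inner circle; we subtract.

Let $U_1$ be the average of $\tilde U$ over the states obtained from $S$ by placing $x_j$ uniformly at distance $R$ from $x_i$. The strong Markov property gives the result with $\beta_S=(U_1-\tilde U(S^\circ))/\log(R/\kappa)$.
\epf

\pf{Theorem \ref{main}}
We construct a Markov chain of states along which both $U$ and $\tilde U$ are almost martingales. A round starts from lattice positions with $d(\mathbf x)\geq\rho$. It consists of two moves, each using new randomness.

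\textbf{First move.} Run $\mathbf W$ until $H=\inf\{t:d(\mathbf W_t)=\rho\}$, and advance the time by $H$. This preserves the mean of $\tilde U$ exactly. By Proposition \ref{brownian}, it changes that of $U$ by $O(\rho^{-0.004}+\rho^2/r)$. If the resulting state $S$ is not simple, we abandon the chain.

\textbf{Second move.} Let $i<j$ be the close pair and $z=[x_j]-[x_i]$. Run the $\ell(\rho)$-truncated lineages of the sample at $\mathbf x$ for time $s(z,\rho)$, and take their anchors as the new positions. If the anchors of $i$ and $j$ are less than $\rho$ apart, merge $j$ into $i$. For this pair, the move is the encounter of Section \ref{proof WM}. That remains true on the torus, since $\rho^{A+2}\ll L$. No other pair can meet.

By Lemma \ref{encounter}, and Proposition \ref{restart} applied to the surviving lineages, this move changes the mean of $U$ by $O(\rho^{-1/3})$. By Lemma \ref{expansion} and Proposition \ref{radius}, the new mean of $\tilde U$ is
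$$\tilde U(S^\circ)+\beta_S\,\E\Big[\mathbf 1_\Ev\log\frac{|Y-Y'|}\kappa\Big]+O(1/\rho)=\tilde U(S^\circ)+\beta_S\log\frac\rho\kappa+O(\rho^{-\gamma})=\tilde U(S)+O(\rho^{-\gamma}).$$

Each second move produces a merger with conditional probability at least $c$. So the expected number of rounds is bounded, however long they last. We stop when one lineage remains, and we also abandon the chain if this has not happened after $\lfloor\rho\rfloor$ rounds, which has probability $O(1/\rho)$. Optional stopping gives
$$|\E\Phi(\tau)-\E\Phi(\tilde\tau)|\leq C\rho^{-\gamma}+\prob[\text{a first move ends in a state that is not simple}].$$

To bound the last term, concatenate the Brownian increments of the first moves, using independent increments for removed lineages and after the chain stops. This gives $n$ independent Brownian motions $\bar{\mathbf W}$ started from $\mathbf x$. The second moves displace each lineage by at most $\rho^{A+3}\leq R$ in total. At a state that is not simple, two distinct pairs of $\bar{\mathbf W}$ are therefore both within $2\sqrt r$.

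The two differences form a non-degenerate four-dimensional Brownian motion, started at distance at least $r$ from the origin, and it has entered $B(0,3\sqrt r)$. Its transition density on $B(0,6\sqrt r)$ is at most $C(t^{-2}e^{-cr^2/t}+L^{-4})$. So it spends mean time at most $C(1+r^2T/L^4)$ in that ball before time $2T$. After entering the smaller ball, it spends mean time at least $cr$ in the larger one during the next $r$ units of time. For $T\geq r$, the probability of entering by time $T$ is thus at most $C(1/r+rT/L^4)$.

In the plane the second term is absent, and we let $T\to\infty$. On the torus we take $T=L^{5/2}$, and note that the first moves have mean total duration $O(L^2\log L)$. As $r\leq L$, in both cases the probability is $O(r^{-1/3})$. This proves (\ref{goal}).

Kantorovich--Rubinstein duality for the metric $1\wedge(\|\cdot\|_\infty/r)$ turns (\ref{goal}) into the required coupling, with $b=\gamma/(10(A+4))$. This $b$ also serves in Theorem \ref{WM}. On the torus, the disc coalescent ends before time $L^3/2$ except with probability $O(L^{-1}\log L)$. The result therefore passes from $p^{\lfloor\sqrt L\rfloor}$ to any population that follows the same local rule.
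\epf

\subsection{Convergence to Kingman's coalescent}

\pf{Corollary \ref{kingman}}
By Theorem \ref{main} it suffices to treat the disc coalescent, for which this is the analogue of the result of Cox (1989). Let $H$ be the time of the first merger, and $D^\pi$ the separation of the pair $\pi$. The Green's function of $\T(L)$ satisfies $\Gamma(z)=(2\pi)^{-1}\log(L/|z|)+O(1)$ and has Laplacian $L^{-2}$ away from the origin. So $\Gamma(D^\pi_t)-\sigma^2t/L^2$ is a martingale until $H$, with initial value $O(\log\log L)$. Stopping at $H\wedge L^2$ shows that $\prob[H\leq L^2]\to0$.

Fix $t$. After time $L^2$, the joint density of two separations is $O(L^{-4})$. The mean time in $[L^2,t\varpi_L+1]$ during which $|D^\pi|\leq\kappa+1$ and $|D^{\pi'}|\leq2L/\log L$ is therefore $O(1/\log L)$. A visit to $\{|D^\pi|\leq\kappa,\ |D^{\pi'}|\leq L/\log L\}$ contributes a mean time bounded below. It follows that, with probability tending to one, every pair that is not merging at time $H\wedge t\varpi_L$ is then at distance at least $L/\log L$.

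Stopping the martingale at that time and dividing by $(2\pi)^{-1}\log L$ gives
$$\prob[H\leq t\varpi_L,\ \text{the pair $\pi$ merges}]=\int_0^t\prob[H>s\varpi_L]\,ds+o(1).$$
Summing over pairs shows that $H/\varpi_L$ is asymptotically exponential with rate $\binom n2$. The same identity shows that the merging pair is asymptotically uniform and independent of $H$. The surviving lineages are again $L/\log L$ apart, and we conclude by induction on $n$.
\epf

\appendix
\section{Proof of Theorem \ref{examples}}\label{app}

Call a random variable \emph{locally determined} if, for some $k$ and every $K$, it equals a function of $\{\xi_{z,t}:|z|\leq K^k,\ 0\leq t<K^k\}$ outside an event of probability $\delta(K)$. A negligible function of $K^{1/k}$ is negligible. So (A2) holds as soon as $p_0(0,\cdot)$ is locally determined and its largest displacement and label have negligible tails.

The first two models have a common construction. Let $u_e(y)$ be the probability that the event $e$ kills an individual at $y$. Mark $e$ with a uniform variable, used to select the parent, and with a Poisson process of \emph{potential offspring} of intensity $m\,u_e(y)\,dy$. Give each of these an independent $\mathrm{Exp}(1)$ \emph{resistance}. Each more recent event $e'$ lowers the resistance at $y$ by $-\log(1-u_{e'}(y))$, and death occurs when it becomes negative. The variable $\xi_{z,t}$ lists the marked events centred in cell $z$ during $[t,t+1)$.

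Potential individuals have exponential lifetimes. Given the events, the potential offspring of different events $e$ that are alive at time $0$ form independent Poisson processes, with intensities
\begin{equation}\label{thinning}
m\,u_e(y)\prod_{e'\text{ between $e$ and time }0}\big(1-u_{e'}(y)\big).
\end{equation}
These add up to $m$. So the potential population is Poisson with intensity $m$, which controls the labels. The state $\eta_t$ records the positions and resistances of the actual individuals. Given all positions and ancestry, these resistances are i.i.d., and we may ignore them in checking (A3). In each example (A1) is clear from the construction, once we know that a lineage passes through finitely many events in finite time.

\subsection{The Gaussian model}

Here every potential individual is actual. By (\ref{thinning}), given the events and the positions at time $0$, the birth events of different individuals are independent, and every event has positive probability. Any two individuals may therefore be siblings, which proves (A3).

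For (A2), compare the population with the one built only from events in $B(0,K)\times[0,K)$. By first moment bounds, the following hold outside an event of probability $\delta(K)$.
\begin{enumerate}
\item Every individual alive in $B(0,K/2)$ during $[0,1]$ was born at one of these events. The omitted events lower its resistance by at most $e^{-K}$. Its resistance is not within $e^{-K}$ of zero at times $0$ and $1$, or at any retained event in between, because the initial resistance has a bounded density. So the two populations coincide in $B(0,K/2)$ at all these times.
\item Each event centred in $B(0,K/4)$ during $[0,1]$ has an individual within $K^{1/8}$ of its centre. Individuals further than $K^{1/4}$ carry at most a fraction $e^{-K^{1/4}}$ of the parental weight. Listing candidates by distance from the centre, the uniform mark selects the same parent in both populations, within $K^{1/4}$ of the centre.
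\item Every individual born in $B(0,K/2)$ during $[0,1]$ is within $K^{1/4}$ of the centre of its event, and $\eta_0$ meets $B(0,K^{1/4})$.
\item There is no time-ordered sequence of $N=\lceil K^{2/3}\rceil$ events in $[0,1]$ which starts within $2K^{1/4}$ of the origin and has steps at most $2K^{1/4}$. Indeed, the expected number is at most $(CK^{1/2})^N/N!$.
\end{enumerate}
The lineages from cell $0$ then stay in $B(0,K/5)$ until time $1$, and are the same in both populations. This proves (A2). The same comparison applies on the torus, with the torus distance in the kernels and $K=\lfloor\sqrt L\rfloor$. Extinction there within time $2L^3$ has probability $\delta(L)$.

\subsection{The disc model}

Let $r_0\leq r\leq r_1$ and $u\leq u_1<1$ on the support of $\zeta$. Write $e\to e'$ if a potential offspring of $e'$ is alive in the disc of $e$ when $e$ occurs. This depends only on the marked events between $e$ and $e'$, inclusive. The \emph{depth} of $e$ is the supremum of the times spanned by paths from $e$. The expected number of paths from $e$ with $N$ steps spanning time at most $K$ is bounded by $(CK)^N/N!$. Such paths are therefore finite in number, and stay within $CK^2$ of $e$ except with probability $\delta(K)$.

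Declare the offspring of $e$ to be actual if $e$ has infinite depth. This happens exactly when its disc contains an actual individual, so we obtain a stationary version of the model.

\begin{lemma}\label{depth}
For $m\geq m_0(\zeta)$, an event added at a given point has infinite depth with positive probability, and has depth in $(K,\infty)$ with probability at most $\delta(K)$.
\end{lemma}

\pf{Lemma \ref{depth}}
We use a standard block and restart argument. Tile the plane by squares $Q_z$ of side $r_0/3$, and time by periods of length $T$. Call $(z,k)$ \emph{good} if, in period $k$:
\begin{itemize}
\item at least one event is centred in $Q_z$, and at most $N$ are centred within $r_0+r_1$ of $Q_z$;
\item each event centred in $Q_z$ has a potential offspring in $Q_z$ with resistance above $-2N\log(1-u_1)$.
\end{itemize}
If $(z,k)$ and $(z',k+1)$ are good and the squares are adjacent, then $e\to e'$ for all events $e,e'$ centred in the respective blocks. Choosing $T$, then $N$, then $m_0$ large makes the probability of being good as close to one as we like. Different periods are independent, and within a period the range of dependence is fixed.

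A finitely dependent field of density close enough to one dominates an i.i.d.\ field of any prescribed density $p<1$ (Liggett, Schonmann \& Stacey 1997). Applying this in each period separately, we obtain i.i.d.\ \emph{open} blocks, all of them good. For $p$ close to one, oriented percolation in one row of squares survives with positive probability, and its lifetime on extinction has an exponential tail (by the contour argument; see Durrett 1984).

Let $e_0$ be the added event, and explore the noise backwards from it. An \emph{attempt} from an event $e$, centred in $Q_z$ in period $k$, succeeds if no earlier event of that period is centred within $r_0+r_1$ of $Q_z$, and $(z,k+1)$ starts an infinite open path. Then $e$ has infinite depth. Given the exploration up to $e$, success has probability at least $c$, and a failure is detected after a time with an exponential tail. Make the first attempt from $e_0$. After each failure, make another from the next event reachable from $e_0$, if there is one.

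Outside an event of probability $\delta(K)$, all potential individuals on paths from $e_0$, up to depth $K$, live for at most $K^{1/4}$. Suppose that this holds and that the depth is in $(K,\infty)$. Then either one of the first $\lfloor\sqrt K\rfloor$ attempts fails after a time longer than $K^{1/4}$, or all of them are made and fail. Both have negligible probability.
\epf

By Lemma \ref{depth} and the Mecke formula, infinite depth may be replaced by depth greater than $K$ for all events in a region of polynomial size, outside an event of probability $\delta(K)$. With the bounds on paths and lifetimes, this shows that the individuals in a cell and their ancestors one unit of time earlier are locally determined. Their displacements have negligible tails. A cell is occupied with positive probability, and the occupancies of $\lfloor\sqrt K\rfloor$ cells spaced about $\sqrt K$ apart are independent up to an error $\delta(K)$. So the distance to the nearest individual also has a negligible tail. This proves (A2).

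On the torus, realise the initial condition by declaring actual all offspring of events earlier than time $2L^3$. Take $K=L^{1/10}$. The planar estimates are local, so outside an event of probability $\delta(L)$ the following hold throughout $[0,2L^3]$: lifetimes are at most $K$, and every event of depth greater than $K$ has depth greater than $3K$. Each such event then points to another, and so has a path to the initial population. Hence an event in $[0,3L^3/2]$ has actual offspring exactly when its depth exceeds $K$. This is the planar local rule.

It remains to check (A3). Let $\Lambda$ be a large square made of squares $Q_z$. We first claim that the law of $\eta_0\cap\Lambda$ given $\eta_0\setminus\Lambda$ is absolutely continuous with respect to the Poisson law on $\Lambda$. Condition on the events, and on all potential individuals except those alive in $\Lambda$ at time $0$. For each of the latter, condition on its birth event and on the set of subsequent events that cover it. This determines $\eta_0\setminus\Lambda$ and which individuals are actual. The remaining positions are independent and uniform on sets of positive area, which proves the claim.

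Let $\mathcal A$ be the set of configurations in which some two individuals of $\Lambda$ have conditional probability zero of being related. Suppose that $\prob[\eta_0\in\mathcal A]>0$. By the claim, for small $h$ the following event has positive probability: $\eta_0\cap\Lambda$ is non-empty, no disc meets $\Lambda$ during $[0,h]$, and the set $\{\omega\subset\Lambda:\omega\cup(\eta_0\setminus\Lambda)\in\mathcal A\}$ has positive Poisson measure.

On this event we insert finitely many events in $[0,h]$, now describing deaths by independent coin tosses. Order the small squares of $\Lambda$ so that the first contains an individual $\iota$ and each later one is adjacent to an earlier one. In a first sweep, an event centred in each square in turn kills exactly the individuals in that square, and has one offspring, placed there. Its parent is $\iota$ for the first square, and the occupant of an adjacent earlier square for the others. In a second sweep, an event centred in each square takes its occupant as parent, kills only that individual, and has offspring only in that square.

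Each of these requirements has positive probability, so by the Mecke formula the law of the modified history is absolutely continuous with respect to the original law. Nothing has changed outside $\Lambda$. Inside, everyone descends from $\iota$, and the law of the configuration is equivalent to the Poisson law. So with positive probability $\eta_0\in\mathcal A$ and all individuals of $\Lambda$ are related. This contradicts the definition of $\mathcal A$, and (A3) follows.

\subsection{The contact process}

Take the graphical representation as the noise, and declare a point occupied if its dual process survives forever. Let $T^D$ be the extinction time of the dual started from a finite set $D$. Throughout the supercritical phase,
$$\prob[t<T^{\{0\}}<\infty]\leq Ce^{-ct},\qquad\prob[T^D<\infty]\leq e^{-c|D|}$$
(Liggett 1999, Theorem I.2.30, which rests on Bezuidenhout \& Grimmett 1990). With the bound $(CK)^N/N!$ on the expected number of paths, the first estimate shows that occupancy and ancestors are locally determined. The second controls the distance to the nearest individual. This gives (A2). The statement on the torus follows as for the disc model, with the lifetime of the dual in place of the depth.

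For (A3), define $\mathcal A$ as above for a box $\Lambda$, and suppose that it has positive probability. For small $h$, with positive probability $\eta_0\in\mathcal A$ and no mark of the graphical representation involves $\Lambda$ during $[0,h]$. Insert deaths and births within $\Lambda$ which remove all individuals but one, fill $\Lambda$ with its descendants, and then restore the original configuration. The modified law is absolutely continuous, the occupied set at time $0$ is unchanged, and all individuals of $\Lambda$ are related. This is again a contradiction.\hfill$\square$

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Allasia, J., Baldasso, R., Blondel, O.\ \& Teixeira, A.\ (2024). Random Markov property for random walks in random environments. arXiv:2409.12515.

Barton, N.H., Depaulis, F.\ \& Etheridge, A.M.\ (2002). Neutral evolution in spatially continuous populations. \emph{Theor.\ Popul.\ Biol.} 61, 31--48.

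Barton, N.H., Etheridge, A.M.\ \& V\'eber, A.\ (2010). A new model for evolution in a spatial continuum. \emph{Electron.\ J.\ Probab.} 15, 162--216.

Barton, N.H., Kelleher, J.\ \& Etheridge, A.M.\ (2010). A new model for extinction and recolonization in two dimensions: quantifying phylogeography. \emph{Evolution} 64, 2701--2715.

Berestycki, N., Etheridge, A.M.\ \& Hutzenthaler, M.\ (2009). Survival, extinction and ergodicity in a spatially continuous population model. \emph{Markov Process.\ Related Fields} 15, 265--288.

Bezuidenhout, C.\ \& Grimmett, G.\ (1990). The critical contact process dies out. \emph{Ann.\ Probab.} 18, 1462--1482.

Birkner, M., \v Cern\'y, J.\ \& Depperschmidt, A.\ (2016). Random walks in dynamic random environments and ancestry under local population regulation. \emph{Electron.\ J.\ Probab.} 21.

Birkner, M., \v Cern\'y, J., Depperschmidt, A.\ \& Gantert, N.\ (2013). Directed random walk on the backbone of an oriented percolation cluster. \emph{Electron.\ J.\ Probab.} 18.

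Birkner, M., Depperschmidt, A.\ \& Schl\"uter, T.\ (2024). Pair coalescence times of ancestral lineages of two-dimensional logistic branching random walks. arXiv:2405.02090.

Cox, J.T.\ (1989). Coalescing random walks and voter model consensus times on the torus in $\Z^d$. \emph{Ann.\ Probab.} 17, 1333--1366.

Cox, J.T.\ \& Durrett, R.\ (2002). The stepping stone model: new formulas expose old myths. \emph{Ann.\ Appl.\ Probab.} 12, 1348--1377.

Durrett, R.\ (1984). Oriented percolation in two dimensions. \emph{Ann.\ Probab.} 12, 999--1040.

Etheridge, A.M., Kurtz, T.G., Letter, I., Ralph, P.L.\ \& Tsui, T.H.L.\ (2024). Looking forwards and backwards: dynamics and genealogies of locally regulated populations. \emph{Electron.\ J.\ Probab.} 29.

Felsenstein, J.\ (1975). A pain in the torus: some difficulties with models of isolation by distance. \emph{Amer.\ Nat.} 109, 359--368.

Forien, R.\ (2022). Stochastic partial differential equations describing neutral genetic diversity under short range and long range dispersal. \emph{Electron.\ J.\ Probab.} 27.

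Koepernik, P.\ (2024). The Brownian spatial coalescent. arXiv:2401.08557.

Lieb, E.H.\ \& Yngvason, J.\ (2001). The ground state energy of a dilute two-dimensional Bose gas. \emph{J.\ Stat.\ Phys.} 103, 509--526.

Liggett, T.M.\ (1999). \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer.

Liggett, T.M., Schonmann, R.H.\ \& Stacey, A.M.\ (1997). Domination by product measures. \emph{Ann.\ Probab.} 25, 71--95.

Mal\'ecot, G.\ (1948). \emph{Les Math\'ematiques de l'H\'er\'edit\'e}. Masson.

Mineka, J.\ (1973). A criterion for tail events for sums of independent random variables. \emph{Z.\ Wahrsch.\ Verw.\ Gebiete} 25, 163--170.

Sawyer, S.\ (1977). Asymptotic properties of the equilibrium probability of identity in a geographically structured population. \emph{Adv.\ Appl.\ Probab.} 9, 268--282.

Wright, S.\ (1943). Isolation by distance. \emph{Genetics} 28, 114--138.

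\endgroup
\end{document}
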